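# Multiplier algebras: an exact criterion for nowhere scatteredness, and permanence of pureness

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a σ-unital C\*-algebra $A$ we give a necessary and sufficient condition for $M(A)$ to be nowhere scattered. We show that bounded divisibility of $A$ gives $M(A)$ the Global Glimm Property, and that $M(A)$ is pure if and only if $A$ is pure. Two examples mark the limits of these results. The first is a simple separable C\*-algebra whose multiplier algebra has a character. The second is a nowhere scattered C\*-algebra without the Global Glimm Property.

## 1. Introduction

Write $Q(A)=M(A)/A$, let $\operatorname{her}(a)$ be the hereditary subalgebra generated by $a$, and let $I(x)$ be the closed ideal generated by $x$. A C\*-algebra $B$

- is *nowhere scattered* if it has no nonzero elementary ideal-quotient;
- has the *Global Glimm Property* (GGP) if for all $a\in B_+$ and $\varepsilon>0$ there is $r\in\operatorname{her}(a)$ with $r^2=0$ and $(a-\varepsilon)_+\in I(r)$;
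- is *pure* if $\mathrm{Cu}(B)$ is almost unperforated and almost divisible.

Each property implies the one listed before it.

### Previous results

Let $A$ be σ-unital. Vilalta [V, Theorem 5.11] proved that $M(A)$ is nowhere scattered under the following hypothesis.

**(V)** For every orthogonal sequence $(a_i)$ in $A_+$ there are $p,n$ such that every $p[a_i]$ is weakly $(2p,n)$-divisible.

Here $x$ is weakly $(k,n)$-divisible if for each $x'\ll x$ there are $y_1,\dots,y_n$ with $ky_j\le x$ and $x'\le\sum_jy_j$. It is $(k,n)$-divisible if the $y_j$ can be taken equal.

Vilalta asked when $M(A)$ is nowhere scattered, whether finite divisibility of each individual element suffices, and when $M(A)$ has the GGP [V, Questions 1.1, 5.13, 5.20]. Stronger conclusions have since been obtained in special cases.

- Ng, Thiel and Vilalta [NTV] showed that $M(A)$ has the GGP if $A$ is nowhere scattered and has real rank zero.
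- Farah and Szabó [FS] showed that $M(A)$ is separably $\mathcal Z$-stable, hence pure, if $A$ is $\mathcal Z$-stable. By the preprint [O], this covers separable nowhere scattered algebras of finite nuclear dimension.
- Perera, Thiel and Vilalta [PTV], building on work of Kaftal, Ng and Zhang, showed that $M(A)$ is pure for certain simple $A$. An example is the stabilization of a simple, separable, unital, exact, pure algebra with finitely many extremal traces.

### New results

A *block sequence* is a sequence $(a_i)$ of pairwise orthogonal positive contractions in $A$ whose sum converges strictly. It satisfies $T(p,n,\varepsilon)$ if for every $k$ there is $l\ge k$ such that for every $m\ge l$ there are $y_1,\dots,y_n\in\mathrm{Cu}(A)$ with

$$
(p+1)y_j\le p\sum_{i=k}^\infty[a_i],\qquad \sum_{i=l}^m[(a_i-\varepsilon)_+]\le y_1+\dots+y_n .
$$

Unlike (V), this condition allows one block to be divided with the help of other blocks.

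**Theorem A.** For σ-unital $A$ the following are equivalent.

1. $Q(A)$ is nowhere scattered.
2. For every block sequence and $\varepsilon>0$, $T(1,n,\varepsilon)$ holds for some $n$.
3. For every block sequence and $\varepsilon>0$, $T(p,n,\varepsilon)$ holds for some $p,n\geq1$.

Consequently, $M(A)$ is nowhere scattered if and only if $A$ is nowhere scattered and (2) holds.

**Theorem B.** Let $A$ be σ-unital. Suppose that for every block sequence $(a_i)$ and $\varepsilon>0$ there are $n$ and $y_i\in\mathrm{Cu}(A)$ with $2y_i\le[a_i]$ and $[(a_i-\varepsilon)_+]\le ny_i$ for all $i$. Then $M(A)$ has the GGP.

**Theorem C.** A σ-unital C\*-algebra $A$ is pure if and only if $M(A)$ is pure.

Theorem A contains Vilalta's theorem. Theorem B applies whenever there is $n$ such that all $[a]$, $a\in A_+$, are $(2,n)$-divisible. It therefore contains the result of [NTV], where $n=3$ works (see [V, Section 3]). Theorem C needs no assumption of simplicity, exactness or $\mathcal Z$-stability, and no restriction on traces.

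**Theorem D.**

1. There is a simple, separable, nuclear C\*-algebra $A$ such that $M(A)$ has a character, although for each $a\in A_+$ there are $y$ and $n$ with $2y\le[a]\le ny$.
2. There is a unital, separable, nuclear, nowhere scattered C\*-algebra with no full square-zero element.

Part (1) answers [V, Question 5.13] negatively. Part (2) shows that the conclusion of Theorem B is strictly stronger than nowhere scatteredness. It gives a negative answer to the Global Glimm Problem [TV2, V2], which to my knowledge was open.

## 2. Preliminaries

We use the following known facts.

**(F1)** Let $a,b\geq0$ and $\eta>0$. If $a\precsim b$, then $(a-\eta)_+=w^*w$ for some $w$ with $ww^*\in\operatorname{her}(b)$. If $\|a-b\|<\eta$, then $(a-\eta)_+\precsim b$. If $a\in I(b)$, then $[(a-\eta)_+]\le N[(b-\delta)_+]$ for some $N$ and $\delta>0$. The Cuntz semigroup of a hereditary subalgebra of $B$ is an ideal of $\mathrm{Cu}(B)$.

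**(F2)** [TV1, Theorem 3.1, Proposition 4.2] An algebra is nowhere scattered if and only if no hereditary subalgebra has a character, if and only if no irreducible representation has a nonzero compact operator in its image. An extension is nowhere scattered if and only if the ideal and the quotient are.

**(F3)** [TV2, Theorems 3.6, 3.10] $B$ has the GGP if and only if for all $a\in B_+$ and $\varepsilon>0$ there are $y\in\mathrm{Cu}(B)$ and $n$ with $2y\le[a]$ and $[(a-\varepsilon)_+]\le ny$. In that case $2$ can be replaced by any $k$. The GGP passes to hereditary subalgebras, quotients and extensions.

**(F4)** An extension is pure if and only if the ideal and the quotient are [PTV, Theorem A]. Pureness passes to hereditary subalgebras, by (F1), and to products [RT, Section 2.3].

**(F5)** [APTV, Theorem 5.7] Write $x<_sy$ if $(k+1)x\le ky$ for some $k$. A C\*-algebra is pure if its Cuntz semigroup has the following two properties.

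- If $x<_sy_0$ and $x<_sy_1$, then $x\le y_0+y_1$.
- There is $N$ such that for all $x'\ll x$ and all $k$, some $y$ satisfies $ky\le x$ and $x'\le N(k+1)y$.

Put $g_\delta(t)=\min(t/\delta,1)$.

**Lemma 1.** Let $D$ have the GGP, and let $c\in D_+$, $\gamma>0$ and $k\ge2$. There are pairwise orthogonal, Cuntz equivalent positive contractions $x_1,\dots,x_k\in\operatorname{her}(c)$ that have equal norms in every representation $\pi$. This common norm is $1$ whenever $\|\pi(c)\|\ge\gamma$.

*Proof.* By (F3) there are $u\in(D\otimes\mathcal K)_+$, $n$ and $\delta>0$ with $k[u]\le[c]$ and $[(c-\gamma/2)_+]\le n[(u-2\delta)_+]$. By (F1) there are $w_1,\dots,w_k$ with $w_j^*w_j=(u-\delta)_+$, with $w_i^*w_j=0$ for $i\neq j$, and with $w_jw_j^*\in\operatorname{her}(c)$. Take $x_j=g_\delta(w_jw_j^*)$. ∎

**Lemma 2.** Let $P=\prod_sB_s$, let $c,d\in P_+$ and $\delta>0$, and fix $p,q,n\ge1$. Suppose that $y_{s,1},\dots,y_{s,n}\in\mathrm{Cu}(B_s)$ satisfy

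$$
qy_{s,j}\le p[(d_s-\delta)_+],\qquad [c_s]\le\sum_jy_{s,j}.
$$

Then there are $Y_1,\dots,Y_n\in\mathrm{Cu}(P)$ with $qY_j\le p[d]$ and $[(c-\delta)_+]\le\sum_jY_j$. If the $y_{s,j}$ do not depend on $j$, the $Y_j$ can be taken equal.

*Proof.* First let $x,z,e$ be positive matrices over $P$ with $ez=z$ and $x_s\precsim z_s$ for all $s$. We observe that $x\precsim e$. Indeed, write $(x_s-\eta)_+=w_s^*w_s$ with $w_sw_s^*\in\operatorname{her}(z_s)$. Then $w=(w_s)$ is bounded and $(x-\eta)_+=w^*ew$.

Choose $y'_{s,j}\ll y_{s,j}$ with $[(c_s-\delta)_+]\le\sum_jy'_{s,j}$. Since $y_{s,j}\le p[d_s]$, (F1) and functional calculus give positive contractions $u_{s,j},v_{s,j}\in M_p(B_s)$ with

$$
v_{s,j}u_{s,j}=u_{s,j},\qquad y'_{s,j}\le[u_{s,j}],\qquad [v_{s,j}]\le y_{s,j}.
$$

Put $Y_j=[(v_{s,j})_s]$. The observation gives the first inequality with $e=g_\delta(d)\otimes1_p$, and the second with $e=\bigoplus_j(v_{s,j})_s$. If the $y_{s,j}$ do not depend on $j$, make all choices independent of $j$. ∎

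### Block algebras

A *block system* in $A$ is a sequence $(B_s)$ of pairwise orthogonal hereditary subalgebras such that $\sum_sx_s$ converges strictly for all $(x_s)\in\prod_sB_s$. Summation is then a \*-homomorphism $\prod_sB_s\to M(A)$. We call its image in $Q(A)$ a *block algebra*.

If $(a_i)$ is a block sequence, $\delta>0$, and $J_1<J_2<\cdots$ are finite intervals, then

$$
B_s=\operatorname{her}\Big(\sum_{i\in J_s}(a_i-\delta)_+\Big)
$$

defines a block system. This holds because $\sum_{i\ge k}g_\delta(a_i)$ acts as a unit on $B_s$ when $J_s\subset[k,\infty)$, and tends strictly to $0$ as $k\to\infty$.

The next lemma is the standard even–odd decomposition, going back to Elliott [E] and Arveson [Ar]; compare [KR, Lemma 4.10].

**Lemma 3.** Let $A$ be σ-unital and $E\subset Q(A)$ a separable subalgebra. There are a positive contraction $f\in Q(A)$ commuting with $E$ and block algebras $D_0,D_1$ with $(1-f)E\subset D_0$ and $fE\subset D_1$.

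*Proof.* Lift a dense sequence of $E$ to $T_1,T_2,\ldots\in M(A)$. Choose a quasicentral approximate unit with $e_0=0$ and $e_{n+1}e_n=e_n$, such that $d_n=(e_n-e_{n-1})^{1/2}$ satisfies $\|[d_n,T_j]\|\le2^{-n}$ for $j<n$.

For $i=0,1$, the algebras $\operatorname{her}(d_n)$ with $n\equiv i\pmod 2$ form a block system. Let $D_i$ be its block algebra and put $F_i=\sum_{n\equiv i}d_n^2$. Then $F_0+F_1=1$. Both $F_iT_j$ and $T_jF_i$ agree with $\sum_{n\equiv i}d_nT_jd_n$ modulo $A$. Let $f$ be the image of $F_1$. ∎

## 3. Proof of Theorem A

The implication (2)⇒(3) is trivial, and the final assertion follows from (F2).

**(1)⇒(2).** Let $b=\sum_ia_i$, and write a dot for images in $Q(A)$. Square-zero elements lift along surjections [AP]. So the quotient of $\operatorname{her}(\dot b)$ by the ideal generated by its square-zero elements has no nonzero square-zero element. This quotient is therefore commutative, and it is zero by (F2).

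Hence there are square-zero elements $r_1,\dots,r_n\in\operatorname{her}(\dot b)$ and $S_1,\dots,S_n\in M(A)$ with

$$
\Big\|\dot b-\sum_{j=1}^n\dot S_j^*r_j^*r_j\dot S_j\Big\|<\varepsilon .
$$

Fix $k$, and put $b_k=\sum_{i\ge k}a_i$. Since $\dot b_k=\dot b$, we can lift $r_j$ to a square-zero element $R_j\in\overline{b_kM(A)b_k}$.

Let $G_{l,m}=\sum_{i=l}^mg_\varepsilon(a_i)\in A$. These contractions tend strictly to $0$ as $l\to\infty$, uniformly in $m\geq l$. So there is $l\geq k$ such that, for all $m\ge l$, the elements $w_j=R_jS_jG_{l,m}\in A$ satisfy

$$
\Big\|G_{l,m}bG_{l,m}-\sum_jw_j^*w_j\Big\|<\varepsilon .
$$

Put $y_j=[w_j^*w_j]$. Since $(G_{l,m}bG_{l,m}-\varepsilon)_+=\sum_{i=l}^m(a_i-\varepsilon)_+$, the second inequality of $T(1,n,\varepsilon)$ holds.

The elements $R_j^*R_j$ and $R_jR_j^*$ are orthogonal and equivalent. Hence $w_j^*w_j\oplus w_j^*w_j\precsim b_k$ over $M(A)$. The left side has entries in $A$, so it is a norm limit of elements $x^*b_kx$ with $x$ a row over $A$. For such $x$ the series $\sum_{i\ge k}x^*a_ix$ converges in norm. Thus $2y_j\le\sum_{i\ge k}[a_i]$ in $\mathrm{Cu}(A)$.

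**(3)⇒(1).** Suppose that (1) fails. By (F2) there are a representation $\pi$ of $Q(A)$ and a positive contraction $x$ such that $\pi(x)$ has rank one. By Lemma 3, $x$ is a sum of two positive contractions lying in block algebras, and one of them has image of rank one. Regarding $\pi$ as a representation of $M(A)$, we obtain a block sequence $(a_i)$ with sum $b$ such that $\pi(b)$ has rank one.

Choose $\delta>0$ with $5\delta<\|\pi(b)\|$. The block sequence $((a_i-2\delta)_+)_i$ satisfies $T(p,n,\delta)$ for some $p,n$. We pass to elements way below the $y_j$ in that condition. This shows that for each $k$ there is $l(k)$ such that, for each $m\ge l(k)$, there are $m'=m'(k,m)$ and $y_1,\dots,y_n$ with

$$
(p+1)y_j\le p\sum_{i=k}^{m'}[(a_i-2\delta)_+],\qquad \sum_{i=l(k)}^m[(a_i-4\delta)_+]\le\sum_jy_j .
$$

Choose $k_0<k_1<\cdots$ recursively so that $k_s\ge l(k_{s-1})$ and $k_{s+2}>m'(k_{s-1},k_{s+1})$ for all $s\geq1$. Put

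$$
c_s=\sum_{k_s\le i<k_{s+1}}(a_i-4\delta)_+,\qquad d_s=\sum_{k_{s-1}\le i<k_{s+2}}(a_i-\delta)_+,\qquad B_s=\operatorname{her}(d_s).
$$

Then there are $y_{s,j}\in\mathrm{Cu}(B_s)$ with $(p+1)y_{s,j}\le p[(d_s-\delta)_+]$ and $[c_s]\le\sum_jy_{s,j}$.

Restrict $s$ to one residue class modulo $3$, so that the $B_s$ form a block system. Let $c=\sum_sc_s$ and $d=\sum_sd_s\le b$. Lemma 2 gives $Y_j\in\mathrm{Cu}(M(A))$ with

$$
(p+1)Y_j\le p[b],\qquad[(c-\delta)_+]\le\sum_jY_j .
$$

Since $\pi(b)$ has rank one, each $Y_j$ has rank zero under $\pi$. Hence $\pi((c-\delta)_+)=0$. Adding the three residue classes and using $\pi(A)=0$, we get $\pi((b-5\delta)_+)=0$. This contradicts the choice of $\delta$. ∎

**Recovering Vilalta's theorem.** Under (V), choose $y_{i,j}$ with $2py_{i,j}\le p[a_i]$ and $[(a_i-\varepsilon)_+]\le\sum_jy_{i,j}$. Then $T(p,n,\varepsilon)$ holds with $l=k$ and $y_j=\sum_{i=l}^my_{i,j}$. The rank count above shows that no $a\in A_+$ has rank one in a representation, so $A$ is also nowhere scattered.

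## 4. A gluing theorem

Lemma 3 writes a positive element of $Q(A)$ as a sum of two pieces, each of which can be divided under the hypotheses of Theorem B or C. The pieces overlap, so their divisors cannot simply be added. We will replace them by orthogonal pieces.

Say that $B$ *splits over* a class $\mathcal C$ of C\*-algebras if the following holds. For every separable subalgebra $E\subset B$ there are a \*-homomorphism $\Phi\colon C([0,1],E)\to B$ and subalgebras $D_0,D_1\in\mathcal C$ of $B$ such that

$$
\Phi(1\otimes x)=x\ \ (x\in E),\qquad \Phi\big(C_0([0,1),E)\big)\subset D_0,\qquad \Phi\big(C_0((0,1],E)\big)\subset D_1 .
$$

This is a variant of the decomposability of Willett and Yu [WY]. By Lemma 3, $Q(A)$ splits over its block algebras, with $\Phi(g\otimes x)=g(f)x$. We write $\iota$ for the identity function on $[0,1]$.

Splitting over algebras with the GGP passes to hereditary subalgebras and quotients. For a hereditary subalgebra $H\supset E$, the range of $\Phi$ lies in $H$, and we use $D_i\cap H$. For a quotient $B/J$, lift the given subalgebra to a separable $E$. Then $\Phi$ maps $C([0,1],E\cap J)$ into $J$, so it descends.

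Splitting over pure algebras passes to $B\otimes\mathcal K$ and to $\ell^\infty(B)$. Indeed, a separable subalgebra lies in $E\otimes\mathcal K$, respectively $\ell^\infty(E)$, for some separable $E\subset B$. Apply $\Phi$ entrywise and use $D_i\otimes\mathcal K$, respectively $\ell^\infty(D_i)$.

**Lemma 4.** In a unital C\*-algebra with the GGP, every self-adjoint element $t$ is a limit of full self-adjoint elements.

*Proof.* Let $\eta>0$. Apply Lemma 1 with $c=(\eta-|t|)_+$, $\gamma=\eta$ and $k=2$, and put $z=2\eta x_1$. We show that $t+z$ is full.

Suppose $\pi(t+z)=0$ for an irreducible representation $\pi$. The operator $\pi(x_1)$ is not invertible, because it is orthogonal to $\pi(x_2)$, which has the same norm. Thus $0$ lies in the spectrum of $\pi(t)$, and $\|\pi(c)\|=\eta$. It follows that $\|\pi(t)\|=\|\pi(z)\|=2\eta$.

On the other hand, $z(|t|-\eta)_+=0$. Hence $\pi(t(|t|-\eta)_+)=0$, which gives $\|\pi(t)\|\le\eta$, a contradiction. ∎

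**Lemma 5.** Let $C$ have a properly infinite unit and split over algebras with the GGP. For $x=x^*\in C$ and $\eta>0$ there is $w=w^*\in C$ with $\|w\|\le\eta$ such that no nonzero unital representation maps $x+w$ to a scalar.

*Proof.* Choose isometries $v_0,v_1,\ldots\in C$ with orthogonal ranges, and put $t_j=\operatorname{Re}(v_{2j}^*xv_{2j+1})$. Apply splitting to $E=C^*(1,t_0,t_1,\dots)$. Put

$$
f=\Phi(\iota\otimes1),\qquad h_0=(\tfrac13-f)_+,\qquad h_1=(f-\tfrac23)_+ .
$$

The element $f$ commutes with every $t_j$.

In $C/I(h_1)$ we have $f\le\frac23$, so the image of $D_0$ contains the image of $E$, including the unit. Apply Lemma 4 in the image of $D_0$ and lift. This gives $z_0=z_0^*\in C$ with $\|z_0\|\le\eta$ such that $t_0+z_0$ is full modulo $I(h_1)$. Symmetrically, there is $z_1=z_1^*$ with $\|z_1\|\le\eta$ such that $t_1+z_1$ is full modulo $I(h_0)$.

A primitive ideal containing $h_0Ch_1$ contains $h_0$ or $h_1$. Therefore $t_0+z_0$, $t_1+z_1$ and $h_0Ch_1$ generate $C$ as an ideal. Since $C$ is unital, there are $r_2,\dots,r_m\in h_0Ch_1$ such that

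$$
t_0+z_0,\quad t_1+z_1,\quad r_2,\dots,r_m \tag{$*$}
$$

already generate $C$ as an ideal. After scaling, $z_j=r_j+r_j^*$ has norm at most $\eta$ for $2\le j\le m$. Put

$$
w=\sum_{j=0}^m\big(v_{2j}z_jv_{2j+1}^*+v_{2j+1}z_jv_{2j}^*\big).
$$

The summands are orthogonal, so $\|w\|\le\eta$.

Suppose that $\rho(x+w)$ is a scalar. Multiplying by $v_{2j}^*$ on the left and $v_{2j+1}$ on the right, and taking real parts, gives $\rho(t_j+z_j)=0$ for $j\le m$. In particular $\rho(z_j)$ commutes with $\rho(f)$, and hence with its spectral projection $P$ for $[0,\frac12]$. For $j\geq2$ we get $\rho(r_j)=P\rho(z_j)(1-P)=0$. So $\rho$ annihilates all the elements in $(*)$, and $\rho=0$. ∎

**Proposition 6.** Let $B$ split over a class $\mathcal C$ of algebras with the GGP. Let $a\in B_+$ and $\varepsilon>0$. Then there are orthogonal positive elements $b_0,b_1\in\operatorname{her}(a)$, each contained in a subalgebra from $\mathcal C$, such that $(a-\varepsilon)_+\in I(b_0+b_1)$.

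*Proof.* Let $K$ be the collection of irreducible representations $\pi$ of $B$ with $\|\pi(a)\|\ge\varepsilon$. Put

$$
a'=(a-\varepsilon/2)_+,\qquad H=\operatorname{her}(a'),\qquad e=g_{\varepsilon/2}(a).
$$

The element $e$ acts as a unit on $H$. In Steps 1–3 we construct a self-adjoint element of $H$ that is not a multiple of $e$ in any $\pi\in K$.

*Step 1: a first candidate.* By splitting, $a'=c_0+c_1$, where each $c_i\in H_+$ lies in a subalgebra with the GGP. Apply Lemma 1 in that subalgebra with $\gamma=\varepsilon/4$ and $k=4$, obtaining $x_{i,1},\dots,x_{i,4}\in H$. Put

$$
s_i=2x_{i,1}-x_{i,2},\qquad s=s_0+s_1 .
$$

We claim that, for $\pi\in K$, $\kappa\in\mathbb R$ and $\eta\geq0$,

$$
\|\pi(s-\kappa e)\|\le\eta\quad\Longrightarrow\quad\|\pi(s-e)\|\le2\eta. \tag{1}
$$

Let $\tau_i=\|\pi(x_{i,1})\|$. Some $\pi(c_i)$ has norm at least $\varepsilon/4$, so $\max(\tau_0,\tau_1)=1$. Restrict to the essential subspace of $\pi(H)$, which is nonzero and on which $\pi(e)=1$. There the spectrum of $\pi(s_i)$ has maximum $2\tau_i$ and minimum $-\tau_i$. Comparing the spectral maxima of $\pi(s_i)$ and $\kappa-\pi(s_{1-i})$ gives

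$$
|2\tau_0-\tau_1-\kappa|\le\eta,\qquad|2\tau_1-\tau_0-\kappa|\le\eta .
$$

Adding twice one expression to the other gives $|\tau_i-\kappa|\le\eta$ for both $i$. Thus $|1-\kappa|\le\eta$, which proves (1).

*Step 2: where the candidate fails, there is a properly infinite projection.* Work in $B/J$, where $J=I(s-e)$. There $e^2=es=s=e$. So the image $p$ of $e$ is a projection, and it is the unit of the image of $H$. In this quotient,

$$
p\le2x_{0,1}+2x_{1,1},\qquad x_{1,2}=(-s_1)_+=(s_0-p)_+\le2x_{0,1}.
$$

Since $x_{1,1}\sim x_{1,2}$, we obtain $[p]\le2[x_{0,1}]$. Therefore

$$
2[p]\le4[x_{0,1}]=[x_{0,1}+\dots+x_{0,4}]\le[p],
$$

and $p$ is properly infinite or zero.

For $\delta>0$ let $J_\delta=I((|s-e|-\delta)_+)$, and let $H_\delta$ be the image of $H$ in $B/J_\delta$. As $\delta\downarrow0$, the inductive limit of the $H_\delta$ is the image of $H$ in $B/J$. The Murray–von Neumann semigroup is continuous under inductive limits. So for small $\delta$, the projection $p$ lifts to a projection $q\in H_\delta$ that is properly infinite or zero. Decreasing $\delta$, we may assume that $\|q-e\|<1$ in $B/J_\delta$.

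*Step 3: correcting the candidate.* If $q=0$, put $w=0$. Otherwise apply Lemma 5 to $qsq$ in $q(B/J_\delta)q\subset H_\delta$, with $\eta=\delta/2$. Lift the resulting perturbation to $w=w^*\in H$ with $\|w\|\le\delta/2$.

Suppose that $\pi(s+w)=\kappa\pi(e)$ for some $\pi\in K$ and $\kappa\in\mathbb R$. By (1), $\|\pi(s-e)\|\le\delta$, so $\pi$ factors through $B/J_\delta$. Since $\|\pi(e)\|=1$, we have $\pi(q)\ne0$. Compressing by $q$ gives $\pi(qsq+w)=\kappa\pi(q)$, contrary to the choice of $w$. Thus

$$
\pi(s+w)\notin\mathbb R\,\pi(e)\qquad(\pi\in K). \tag{2}
$$

*Step 4: the orthogonal pieces.* Define $h\in C([0,1],\operatorname{her}(a))$ by

$$
h(\theta)=(1-2\theta)e+\theta(1-\theta)(s+w).
$$

By (2), $\pi(h(\theta))\ne0$ for all $\pi\in K$ and all $\theta$. So every irreducible representation of $C([0,1],B)$ that annihilates $h$ also annihilates $1\otimes(a-\varepsilon)_+$. That is, $1\otimes(a-\varepsilon)_+\in I(h)$.

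Countably many functions witness this relation. It therefore holds in $C([0,1],E)$ for some separable $E\subset B$ containing $a$ and $s+w$. Take $\Phi,D_0,D_1$ for this $E$, and put

$$
b_0=\Phi(h_+),\qquad b_1=\Phi(h_-).
$$

Since $h(1)=-e$ and $h(0)=e$, we have $b_0\in D_0$ and $b_1\in D_1$. These elements are orthogonal and lie in $\operatorname{her}(a)$. Finally, $(a-\varepsilon)_+\in I(\Phi(h))=I(b_0+b_1)$. ∎

**Theorem 7.**

(a) If $B$ splits over algebras with the GGP, then $B$ has the GGP.

(b) If $B$ splits over pure algebras, then $B$ is pure.

*Proof.* (a) Given $a$ and $\varepsilon$, take $b_0,b_1$ from Proposition 6. By (F1),

$$
[(a-2\varepsilon)_+]\le N\big([(b_0-\delta)_+]+[(b_1-\delta)_+]\big)
$$

for some $N$ and $\delta>0$. Applying (F3) in the subalgebras containing the $b_i$, we find $y_0,y_1$ and $n$ with $2y_i\le[b_i]$ and $[(b_i-\delta)_+]\le ny_i$. Then $y=y_0+y_1$ satisfies $2y\le[b_0+b_1]\le[a]$ and $[(a-2\varepsilon)_+]\le Nny$.

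(b) We may assume that $B$ is stable. We verify the two conditions of (F5).

*Comparison.* Suppose $(k_i+1)[a]\le k_i[d_i]$ for $i=0,1$. These relations hold in a separable subalgebra $E$ containing $a,d_0,d_1$. Take $\Phi,D_0,D_1$ for $E$, and put $f_0=1-\iota$ and $f_1=\iota$. Then

$$
(k_i+1)[f_i\otimes a]\le k_i[f_i\otimes d_i]
$$

holds in $C([0,1],E)$. Hence it holds in the ideal $C_0([0,1),E)$ for $i=0$, and in $C_0((0,1],E)$ for $i=1$. Almost unperforation of $\mathrm{Cu}(D_i)$ gives $\Phi(f_i\otimes a)\precsim\Phi(f_i\otimes d_i)\le d_i$. As $a=\Phi(f_0\otimes a)+\Phi(f_1\otimes a)$, we get $[a]\le[d_0]+[d_1]$.

*Divisibility.* We claim that there is a single $N$ with the following property. Every positive contraction $a\in B$ admits orthogonal positive elements $b_0,b_1\in\operatorname{her}(a)$, each in a pure subalgebra, with

$$
[(a-\tfrac12)_+]\le N[b_0+b_1]. \tag{3}
$$

Otherwise, choose a counterexample $a_N$ for each $N$. Apply Proposition 6 to $(a_N)_N\in\ell^\infty(B)$ with $\varepsilon=\frac14$. By (F1), inequality (3) holds in $\ell^\infty(B)$ with some constant $N_0$. Images of pure algebras are pure, so evaluation at the coordinate $N_0$ gives a contradiction.

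Now let $x'\ll x$ and $k\geq1$. Choose a positive contraction $a$ with $[a]=x$ and $x'\ll[(a-\frac12)_+]$, and take $b_0,b_1$ as in (3). For some $\delta>0$ we have $x'\le N\sum_i[(b_i-\delta)_+]$. Almost divisibility in the pure subalgebras gives $y_i$ with $ky_i\le[b_i]$ and $[(b_i-\delta)_+]\le(k+1)y_i$. Then $y=y_0+y_1$ satisfies $ky\le x$ and $x'\le N(k+1)y$. ∎

## 5. Proofs of Theorems B and C

**Proof of Theorem B.** Block sequences with one nonzero term show that $A$ has the GGP.

Let $(B_s)$ be a block system, let $d\in\prod_sB_s$ be a positive contraction, and let $\delta>0$. Apply the hypothesis to the block sequence $((d_s-\delta)_+)_s$. We obtain $n$ and $y_s\in\mathrm{Cu}(B_s)$ with

$$
2y_s\le[(d_s-\delta)_+],\qquad[(d_s-2\delta)_+]\le ny_s .
$$

Lemma 2 gives $Y$ with $2Y\le[d]$ and $[(d-3\delta)_+]\le nY$. So $\prod_sB_s$ has the GGP, and hence so does every block algebra. By Lemma 3 and Theorem 7(a), $Q(A)$ has the GGP. By (F3), so does $M(A)$. ∎

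**Proof of Theorem C.** If $M(A)$ is pure, so is its ideal $A$. Conversely, let $A$ be pure. Each block algebra is a quotient of a product of hereditary subalgebras of $A$, so it is pure by (F4). By Lemma 3 and Theorem 7(b), $Q(A)$ is pure. By (F4), so is $M(A)$. ∎

**Corollary 8.** If $A$ is σ-unital and purely infinite, then $M(A)$ is purely infinite.

*Proof.* Theorem B applies with $y_i=[a_i]$. Also, $M(A)$ is weakly purely infinite, and a weakly purely infinite algebra with the GGP is purely infinite [KR, Propositions 4.11, 4.15]. ∎

This was asked by Kirchberg and Rørdam, and proved for real rank zero in [NTV].

**Remark 9.** The hypothesis of Theorem B is also necessary when $A$ is a countable direct sum of unital algebras. Suppose that $M(A)$ has the GGP, and let $n_i<\infty$ be the least constant that works for $a_i$ and $\varepsilon$. Assume that $(n_i)$ is unbounded. Since $a_i\to0$ strictly, we can pass to a subsequence with $n_i\to\infty$ and find orthogonal central projections $z_i\in A$ with $\|a_i(1-z_i)\|<\varepsilon$. Apply (F3) to $\sum_ia_iz_i$ and cut down by $z_i$. This bounds the $n_i$, a contradiction.

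## 6. Proof of Theorem D

### A simple separable algebra whose multiplier algebra has a character

We use the Euler class method of Villadsen [Vi], which Robert and Rørdam [RR] applied to divisibility.

Let $\overline{\mathbb N}$ be the one-point compactification of $\{1,2,\dots\}$. Put

$$
Y_m=\prod_{1\le j<m}\mathbb{CP}^{2^j},\qquad X_m=\overline{\mathbb N}\times Y_m .
$$

Let $L_j$ be the tautological line bundle of the $j$-th factor; we suppress pullbacks. Fix a dense sequence in $\overline{\mathbb N}\times\prod_{j\geq1}\mathbb{CP}^{2^j}$, and let $\xi_m\in X_m$ be the projection of its $m$-th term. Define bundles $V_m$ over $X_m$ by

$$
V_1=\vartheta\ \text{ (the trivial line bundle)},\qquad V_{m+1}=V_m\oplus(V_m|_{\xi_m}\otimes L_m).
$$

Let $B$ be the inductive limit of $B_m=\Gamma(\operatorname{End}V_m)$ under the unital embeddings $b\mapsto b\oplus(b(\xi_m)\otimes1)$. Every nonzero element of $B_m$ becomes nowhere zero, hence full, at a later stage. So $B$ is simple. It is also unital, separable, nuclear and infinite-dimensional.

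Let $t_k\in B_k$ be the projection onto $\vartheta$, and let $p_k$ be its cut-down to the clopen set $\{k\}\times Y_k$. In $B$, the $p_k$ are pairwise orthogonal, and $p_l\le t_k$ for $l\ge k$. At stage $m\ge k$, the range of $t_k$ is $\vartheta\oplus F$, where

$$
F\cong\bigoplus_{k\le j<m}L_j^{\oplus2^{j-k}} .
$$

*Claim.* For $l\ge k$ and self-adjoint $x_1,\dots,x_k\in t_kBt_k$, there is a state $\omega$ on $B$ with $\omega(p_l)=1$ and $\omega(x_i^2)=\omega(x_i)^2$ for all $i$.

By approximation and weak\* compactness, we may assume that $x_i\in t_kB_mt_k$ for some $m>l$. Apply the $x_i$ to the unit section of $\vartheta$ and take the components in $F$. This gives a section of $F^{\oplus k}$ over $\{l\}\times Y_m$. The Euler class of this bundle is

$$
\prod_{k\le j<m}c_1(L_j)^{k2^{j-k}},
$$

which is nonzero because $k2^{j-k}\le2^j$. So the section vanishes at some point. At that point the unit vector of $\vartheta$ is a common eigenvector of the $x_i$. Any extension of its vector state to $B$ proves the claim.

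Put $P_m=p_1+\dots+p_m$, with $P_0=0$, and let $A=\overline{\bigcup_mP_mBP_m}$. This is a hereditary subalgebra of $B$, so it is simple, separable and nuclear. For nonzero $a\in A_+$, the algebra $\operatorname{her}(a)$ is noncommutative, so it contains a nonzero square-zero element $r$. With $y=[r^*r]$ we get $2y\le[a]\le[1_B]\le ny$ in $\mathrm{Cu}(B)=\mathrm{Cu}(A)$, for some $n$.

Let $T_1,\dots,T_k\in M(A)$ be self-adjoint, and let $m\ge l\ge k$. Put $R=P_m-P_{k-1}$, and apply the claim to $x_i=RT_iR$. The state $\varphi(T)=\omega(p_lTp_l)$ on $M(A)$ satisfies

$$
0\le\varphi(T_i^2)-\varphi(T_i)^2=\varphi\big(T_i(1-R)T_i\big)\le\|P_{k-1}T_ip_l\|^2+\|(1-P_m)T_ip_l\|^2 .
$$

The right side is arbitrarily small if we choose first $l$ and then $m$ large. By weak\* compactness, some state on $M(A)$ satisfies $\varphi(T^2)=\varphi(T)^2$ for all self-adjoint $T$. Such a state is a character. ∎

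Condition (V) passes to hereditary subalgebras, so $B$ fails (V), although $M(B)=B$ is nowhere scattered. Thus (V) is strictly stronger than the criterion of Theorem A.

### A nowhere scattered algebra without the Global Glimm Property

The obstruction below is the Borsuk–Ulam theorem for products of spheres, in the form used by Guth [G]. The construction is a noncommutative relative of an example of Dranishnikov [D]. By [BK], the base space has to be infinite-dimensional.

Let $C$ be the CAR algebra, generated by anticommuting self-adjoint unitaries $c_1,c_2,\dots$. The compact group $G=\prod_{j\ge1}\{\pm1\}$ acts on $C$ by $\alpha_g(c_j)=g_jc_j$. It acts on $Y=\prod_{j\ge1}S^{2^{j-1}}$ by coordinatewise antipodal maps. Put

$$
D=\{f\in C(Y,C):f(gy)=\alpha_g(f(y))\text{ for all }g,y\}.
$$

This algebra is unital and separable. It is nuclear, being the fixed point algebra of a compact group action on a nuclear algebra.

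Each evaluation $\mathrm{ev}_y\colon D\to C$ is surjective, because $y'\mapsto\langle y_j',y_j\rangle c_j$ belongs to $D$. An irreducible representation $\pi$ restricts to evaluation at some orbit $Gy$ on the central subalgebra $C(Y/G)$. If $f(y)=0$, then $f^*f\le\|f(\cdot)\|^2\in C(Y/G)$ gives $\pi(f)=0$. So $\pi$ factors through $C$, and $D$ is nowhere scattered by (F2).

Suppose that $r\in D$ is full and $r^2=0$. Then $h=r+r^*$ is nowhere zero, and each $h(y)$ has trace zero. Let $\mathbb E_n$ be the trace-preserving conditional expectation onto $C_n=C^*(c_1,\dots,c_n)$. It is equivariant, and $\mathbb E_n\circ h\to h$ uniformly. So $\mathbb E_n\circ h$ is nowhere zero for some $n$.

Fixing the coordinates beyond $n$, we obtain a nowhere zero $\{\pm1\}^n$-equivariant map

$$
\prod_{j\le n}S^{2^{j-1}}\longrightarrow W=\{x\in C_n:x=x^*,\ \operatorname{tr}(x)=0\}.
$$

The real vector space $W$ is a direct sum of lines indexed by the nonempty sets $S\subset\{1,\dots,n\}$. The line for $S$ is spanned by a self-adjoint multiple of $\prod_{j\in S}c_j$, and the group acts on it by $\prod_{j\in S}g_j$.

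Our map is therefore a nowhere zero section of a real vector bundle over $\prod_{j\le n}\mathbb{RP}^{2^{j-1}}$ whose top Stiefel–Whitney class is

$$
\prod_{S\ne\emptyset}\ \sum_{j\in S}u_j\ \in\ \mathbb F_2[u_1,\dots,u_n]\big/\big(u_j^{2^{j-1}+1}:j\le n\big).
$$

In the lexicographic order with $u_n>\dots>u_1$, the leading monomial of this polynomial is

$$
\prod_{S\neq\emptyset}u_{\max S}=\prod_ju_j^{2^{j-1}} .
$$

It survives in the quotient, so the class is nonzero. This contradicts the existence of a nowhere zero section.

Hence $D$ has no full square-zero element, and the GGP fails for $a=1$. ∎
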